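# Invariant scalar product for SU(2) conformal blocks in arbitrary genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** The scalar product preserved by the SU(2) WZW connection is constructed, for all genera, levels and weights, as a convergent finite-dimensional integral. The construction rests on a Fourier integral of the off-shell Bethe correlator over the Jacobian, which embeds the WZW connection in a Gauss–Manin connection.

## 1 Introduction

The conformal blocks of the WZW model form a vector bundle with a projectively flat connection over the moduli of pointed curves [TUY]. Without marked points this is Hitchin's connection [Hi, La]. For SU(2) an invariant scalar product is known to exist, through the identification of the monodromy with quantum representations [AU], and Hodge structures on the blocks have been obtained from rigidity [Go]. Neither argument gives the norm of a block. Gawędzki and his coauthors derived integrals for this norm by formal functional integration, in genus zero [FGK], in genus one [FG] and in higher genus [Ga], leaving convergence as a conjecture. In genus zero Ramadas [Ra] proved convergence and deduced invariance from Hodge theory; see also [Lo1], and [Be] for all simple Lie algebras. In positive genus Looijenga [Lo2] placed the blocks in the cohomology of configuration spaces, but to our knowledge the problem of a convergent invariant integral has remained open. We solve it for SU(2). To each block we attach a square integrable holomorphic form on a configuration space of the curve. We show that this map takes the WZW connection to the Gauss–Manin connection, and that the $L^2$ norm is invariant, both up to a scalar. The full statement closes Section 6.

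The new difficulty in positive genus is that the Bethe correlator depends on a line bundle, and the connection differentiates with respect to it. Sklyanin and Takebe [ST] met the same difficulty in the XYZ Gaudin model, where the line bundle appears as a gauge parameter. They kept the off-shell formula with its unwanted terms and took a Fourier integral over a period of that parameter, which turns the derivatives into numbers. We take this integral over $g$ periods of the Jacobian, away from the critical level. The unwanted terms then add up to an exact form.

Some other ingredients are also borrowed. The local identity in Section 5 comes from the topological twist of the $N=2$ coset construction [KS, EY]. The convergence and Hodge arguments of Section 6 follow [Ra, Lo1]. Integral solutions in genus one were found in [FV], and local systems of Heisenberg type like ours occur in the homological models of [DM].

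## 2 SU(2) WZW model

Fix an integer $k\ge1$ and put $\kappa=k+2$. The nonzero brackets of the affine algebra of level $k$ are
$$[h_m,h_n]=2km\delta_{m+n,0},\quad [h_m,e_n]=2e_{m+n},\quad [h_m,f_n]=-2f_{m+n},\quad [e_m,f_n]=h_{m+n}+km\delta_{m+n,0}.$$
Let $\mathcal H_\lambda$, $0\le\lambda\le k$, be its irreducible integrable modules, graded by the depth $n\ge0$. A weight $\mu$ of $h_0$ occurs at depth $n$ only if [Ka, Prop. 11.4]
$$4kn\ge\mu^2-\lambda^2. \tag{2.1}$$

Let $C$ be a compact Riemann surface of genus $g\ge1$ with distinct points $p_1,\dots,p_N$, local coordinates at them, and weights $\lambda_i$. A *conformal block* $s$ is a linear form on $\bigotimes\mathcal H_{\lambda_i}$ invariant under the $sl_2$-valued meromorphic functions with poles only at the $p_i$. We assume that $\sum\lambda_i$ is even, since otherwise $s=0$. We also assume $N\ge1$, since a point of weight $0$ can always be added. Two facts are taken from [TUY] and [FB, Ch. 10, 17].

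First, vectors of $\mathcal H_0$ can be inserted at further points. The correlators $\langle\cdots\rangle_s$ so obtained are meromorphic in these points. They have poles only where points meet, and their expansions there are given by the vertex operators. They vanish unless the weights add up to zero, and inserting the vacuum $|0\rangle$ changes nothing. For $X\in sl_2$ we write $X(w)$ for the insertion of $X_{-1}|0\rangle$, which is a one-form in $w$.

Second, the blocks form a holomorphic vector bundle over the Teichmüller space, with a connection $\nabla$ defined up to a scalar one-form. Let $z\ne p_i$ and let $w$ be a coordinate near $z$. The *Schiffer variation* at $z$ is the tangent vector that lifts to a vector field $\tilde\xi$ along $C$ in the universal curve, tangent to the sections $p_i$, whose only singularity is the pole $(z-w)^{-1}\partial_w$. These variations span the tangent space. Let $\delta_z$ be the Lie derivative along $\tilde\xi$, applied to all insertion points. For any set $\mathcal S$ of insertions of Virasoro primary vectors,
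$$\delta_z\langle\mathcal S\rangle_s=\langle\mathcal S\rangle_{\nabla s}+\langle T(z)\mathcal S\rangle_s+\beta\langle\mathcal S\rangle_s,\qquad
T=\frac1\kappa\Bigl(\frac14h_{-1}^2+e_{-1}f_{-1}-\frac12h_{-2}\Bigr)|0\rangle. \tag{2.2}$$
Here $\nabla s$ is taken in the direction of the variation. Throughout, $\beta$ denotes a scalar which may change from line to line but does not depend on $s$ or on the insertions away from the $p_i$.

The vectors $V_+\propto e_{-1}^k|0\rangle$ and $V_-\propto f_{-1}^k|0\rangle$ have weights $\pm2k$ and give $k$-differentials. Embed $\mathcal H_0$ in the $k$-th tensor power of the level one lattice module. Then $V_\pm$ become tensor powers of the root vertex operators, so with a suitable normalization
$$V_+(z+t)V_-(z)=t^{-2k}\Bigl(1+t\,h(z)+\tfrac12t^2\bigl(h_{-1}^2(z)+h'(z)\bigr)+O(t^3)\Bigr). \tag{2.3}$$

We call *elementary* the vectors $|0\rangle$, $e_{-1}|0\rangle$, $f_{-1}|0\rangle$, $V_\pm$, and the highest and lowest vectors of depth zero in $\mathcal H_\lambda$. All of them are Virasoro primary. For an elementary vector $v$ of weight $\mu$,
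$$V_\pm(t)\,v=O(t^{\pm\mu}). \tag{2.4}$$
Indeed, if $v$ has depth $n$, then $n-(\mu^2-\lambda^2)/4k<1$ in each case. The coefficient of $t^l$ has depth $l+k+n$ and weight $\mu\pm2k$. If it is nonzero, (2.1) gives $l>\pm\mu-1$.

## 3 Theta correlators

Fix a canonical homology basis. The period matrix $\tau$, the differentials $\omega$, the Abel map $A$, the prime form $E$, Fay's differential $\sigma$ and Riemann's vector $\Delta$ are reviewed in the Appendix. For an integer $L\ge1$, the functions
$$\theta^L_\nu(\zeta)=\sum_{n\in\nu+L\mathbf Z^g}\exp\frac{\pi i\,n\cdot\tau n+2\pi i\,n\cdot\zeta}{L},\qquad \nu\in(\mathbf Z/L)^g,$$
are a basis of the entire functions $\vartheta$ satisfying
$$\vartheta(\zeta+L\mathbf 1_c)=\vartheta(\zeta),\qquad \vartheta(\zeta+L\tau\mathbf 1_c)=e^{-\pi iL\tau_{cc}-2\pi i\zeta_c}\vartheta(\zeta), \tag{3.1}$$
where $\mathbf 1_c$ is the $c$-th unit vector. For $L=1$ we write $\theta$.

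Place integer charges $q_a$ at points $w_a$ of the universal cover $\tilde C$, with $\sum q_a=Q(g-1)$ for an integer $Q$. Define
$$G^{L,Q}_\nu=P\,\theta_\nu^L(\zeta),\qquad P=\prod_{a<b}E(w_a,w_b)^{q_aq_b/L}\prod_a\sigma(w_a)^{Qq_a/L},\qquad \zeta=\sum_aq_aA(w_a)-Q\Delta. \tag{3.2}$$
This is a multivalued differential of weight $q_a(q_a+Q)/2L$ in $w_a$.

When $w_a$ goes round $\mathcal A_c$, the function $\theta^L_\nu$ is multiplied by $e^{2\pi iq_a\nu_c/L}$. When it goes round $\mathcal B_c$, the index $\nu$ is shifted by $q_a\mathbf 1_c$, and the accompanying factor $e^{-(\pi iq_a^2\tau_{cc}+2\pi iq_a\zeta_c)/L}$ cancels against that of $P$, by (A.1). The branches of $P$ contribute only roots of unity of bounded order. Hence the vector $(G_\nu^{L,Q})$ has a finite unitary monodromy group, which stays constant when the curve varies.

Put $\ell(z,w)=\partial_z\log E(z,w)$ and introduce the commuting operators
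$$J(z)=\sum_aq_a\ell(z,w_a)+Q\frac{\sigma'(z)}{\sigma(z)}+L\,\omega(z)\cdot\partial_\zeta, \tag{3.3}$$
where $\partial_\zeta$ acts on the theta function only. By (3.2), adding charges $\alpha$ at $z'$ and $-\alpha$ at $z$, ahead of the other points, amounts to applying
$$E(z',z)^{-\alpha^2/L}\exp\Bigl(\frac\alpha L\int_z^{z'}J\Bigr). \tag{3.4}$$
If $J_{\rm reg}(w_a)$ denotes the constant term in the Laurent expansion of $J$ at $w_a$, then
$$\partial_{w_a}G^{L,Q}_\nu=\frac{q_a}L\,J_{\rm reg}(w_a)\,G^{L,Q}_\nu. \tag{3.5}$$
Finally, it is shown in the Appendix that
$$\delta_zG^{L,Q}_\nu=\frac1{2L}\bigl(J(z)^2-QJ'(z)\bigr)G^{L,Q}_\nu+\beta\,G^{L,Q}_\nu, \tag{3.6}$$
with $\beta$ independent of $\nu$ and of the $w_a$.

Two cases will be used. For $(L,Q)=(1,1)$ there is one function, which we call $\Gamma$. It is the correlator of free fermions of weights $1$ and $0$, and it is single valued on $C$ [VV]. We denote its charges by $m_a$, the argument of its theta function by $\chi$, and its operator (3.3) by $I$. The letters $G_\nu$, $P$, $q_a$, $\zeta$, $J$ are kept for the case $(L,Q)=(2\kappa,2)$.

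## 4 Fourier integral of the Bethe correlator

Put $d=\lfloor g/2\rfloor$. A *collection* is a set of distinct points $w_a$, including the $p_i$, each carrying an elementary vector of weight $\mu_a$ and an integer $m_a$, such that
$$\sum\mu_a=-2kd,\qquad \sum m_a=g-1-2d. \tag{4.1}$$
Take $r\ge2g$ and add *auxiliary points*: $x_1,\dots,x_{r+d}$ carrying $(V_+,2)$, and $x'_1,\dots,x'_r$ carrying $(V_-,-2)$. Let $F$ be the correlator of all these vectors in a block $s$. Let $\Gamma$ have the charges $m$, and let $G_\nu$ have the charges $q=\mu+2m$, with the auxiliary points written first. The gauge parameter is
$$u=\sum A(x_i)-\sum A(x_i').$$

Let $\Pi$ be the product of the factors $E(w,w')^{\mu\mu'/2k}$ over all pairs containing an auxiliary point, again written first. Its exponents are integers, and it is a $k$-differential in each auxiliary point. By (2.4), $Z=F/\Pi$ is a holomorphic function of the auxiliary points on $\tilde C$, symmetric in each of the two groups.

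By (A.1), $Z$ is invariant under the cycles $\mathcal A_c$. When a deck transformation changes $u$ to $u+\tau\mathbf 1_c$, it is multiplied by
$$\exp\Bigl(-2\pi ik\tau_{cc}-2\pi i\sum\mu A_c(w)\Bigr), \tag{4.2}$$
where the sum runs over all points. This factor depends on the auxiliary points only through $u$. Thus $Z$ is a section of a line bundle pulled back by
$${\rm Sym}^{r+d}C\times{\rm Sym}^rC\to{\rm Pic}^dC.$$
For $r\ge 2g$ this map is a surjective submersion with compact connected fibres. Therefore $Z=Z(u)$ is an entire function of $u$. Letting one $x$ tend to one $x'$ and using (2.3), we see that it does not depend on $r$.

We have $\zeta=\sum\mu A(w)+2\chi$, which equals $2\kappa u$ plus terms free of the auxiliary points. By (4.2), the product $Z(u)\theta(\chi)$ satisfies (3.1) in $\zeta$ with $L=2\kappa$. Moreover, for an auxiliary point $x$ of sign $\pm$, the factor $E(x,w)$ has exponent $\pm(\mu+2m)$ and $\sigma(x)$ has exponent $\pm2$, both in $\Pi\Gamma$ and in $G_\nu$. Consequently
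$$W:=F\,\Gamma=\sum_{\nu\in(\mathbf Z/2\kappa)^g}\Omega_\nu\,G_\nu, \tag{4.3}$$
where the coefficients $\Omega_\nu$ depend neither on the auxiliary points nor on $r$. They are unique, because the $G_\nu$ are linearly independent as functions of the auxiliary points. Explicitly,
$$\Omega_\nu=R\;e^{-\pi i\nu\cdot\tau\nu/2\kappa}\int_{[0,1]^g}e^{-\pi i\nu\cdot\zeta/\kappa}\,Z(u)\,\theta(\chi)\,du. \tag{4.4}$$
Here $R$ is the quotient of the remaining factors $E$ and $\sigma$ of $\Gamma$ by those of $G_\nu$.

We now specify the *Bethe collection*. Put $\varepsilon=0$ for odd $g$ and $\varepsilon=1$ for even $g$, so that $2d=g-1+\varepsilon$.

- Each $p_i$ carries the highest vector and $m=0$, so that $q_i=\lambda_i$. The exception is $p_1$ when $\varepsilon=1$. It then carries the lowest vector of depth zero and $m=-1$, so that $q_1=-\lambda_1-2$.
- The points $y_1,\dots,y_M$ carry $f_{-1}|0\rangle$ and $m=0$.

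Condition (4.1) fixes
$$M=kd+\tfrac12\sum_i\lambda_i-\varepsilon\lambda_1\ge0.$$
From now on $F$, $W$ and $\Omega_\nu=\Omega_\nu(s)$ refer to this collection. Up to a factor independent of the $y_j$,
$$R=\prod_{j<l}E(y_j,y_l)^{-2/\kappa}\prod_{j,i}E(y_j,p_i)^{q_i/\kappa}\prod_j\sigma(y_j)^{2/\kappa}. \tag{4.5}$$

Let $U$ be the space of $M$ distinct ordered points in $C\setminus\{p_i\}$. In each $y_j$, $W$ is a single valued one-form and $G_\nu$ has weight zero. Hence $\Omega=(\Omega_\nu)$ is a holomorphic $M$-form on $U$ with values in a unitary local system $\mathcal L$ of finite monodromy, dual to that of the $G_\nu$.

Let us check that $\Omega(s)=0$ implies $s=0$. If $\Omega(s)=0$, then $F=0$ for all $r\ge2g$. Consider the correlators containing the auxiliary vectors, the chosen vectors at the $p_i$, $a$ currents $e$, $b$ currents $h$, and any number of currents $f$. The number of $f$'s must be $M+a$ for a nonzero result. For $a=0$ these correlators vanish, since each $h$ is produced by an extra pair $V_+V_-$, by (2.3).

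Proceed by induction on $(a,b)$ in lexicographic order, and regard such a correlator as a function of the position of one current $e$. Its polar parts at the other currents are correlators with smaller $(a,b)$, so they vanish. By (2.4) it is then a holomorphic section of
$$K_C(\varepsilon p_1-2D),\qquad D=\sum x_i-\sum x_i'.$$
This bundle has degree $g-1$ and has no nonzero sections for generic $D$. So all these correlators vanish. Taking residues of the currents, we can apply any modes to the vectors at the auxiliary points and at the $p_i$. Since the modules are irreducible, $s=0$.

## 5 Unwanted terms

Let $s$ be a holomorphic section of the bundle of blocks, and let $z$ be distinct from all insertion points. Denote by $a$, $a_2$ and $b$ the correlator $F$ with one more insertion at $z$, namely of $h_{-1}|0\rangle$, $h_{-1}^2|0\rangle$ and $e_{-1}f_{-1}|0\rangle$ respectively. The sign $\equiv$ means equality up to a term $\beta W$, and a prime means $\partial_z$.

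Apply $\delta_z$ to (4.3). By (2.2) and (3.6),
$$\sum_\nu\bigl(\delta_z\Omega_\nu-\Omega_\nu(\nabla s)\bigr)G_\nu\equiv\frac1\kappa\Bigl(\frac{a_2}4+b-\frac{a'}2\Bigr)\Gamma+\frac F2(I^2-I')\Gamma-\frac1{4\kappa}\sum_\nu\Omega_\nu(J^2-2J')G_\nu. \tag{5.1}$$

To evaluate the last sum, write (4.3) with $r+1$ in place of $r$, putting the two new auxiliary points at $z+t$ and $z$. The coefficients $\Omega_\nu$ do not change. Expand in $t$ by (2.3) and (3.4), and recall that $E(z+t,z)=t+O(t^3)$. The first two orders after the leading one give
$$\sum_\nu\Omega_\nu\,JG_\nu=(a+2FI)\Gamma, \tag{5.2}$$
$$\sum_\nu\Omega_\nu\,J^2G_\nu\equiv(a_2+4aI+4FI^2)\Gamma. \tag{5.3}$$
In obtaining (5.3) we have subtracted the derivative of (5.2). The same argument proves (5.2) for any collection. Substituting into (5.1) and using $\kappa-2=k$, we find
$$\kappa\sum_\nu\bigl(\delta_z\Omega_\nu-\Omega_\nu(\nabla s)\bigr)G_\nu\equiv\Bigl(b-aI+\frac k2F\,(I^2-I')\Bigr)\Gamma. \tag{5.4}$$

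The right-hand side is a residue. Insert $e(z')f(z)$ into $F$, add the charges $-1$ at $z'$ and $+1$ at $z$ to $\Gamma$, and multiply the two results. This gives a meromorphic one-form $\Phi(z')$ on $C$. With $t=z'-z$, its two factors are
$$\frac{kF}{t^2}+\frac at+b+O(t),\qquad \frac1t\Bigl(1-tI+\frac{t^2}2(I^2-I'+\beta)+O(t^3)\Bigr)\Gamma.$$
So the residue of $\Phi$ at $z$ is the right-hand side of (5.4), up to $\beta W$.

At an auxiliary point of sign $\pm$, the first factor has order at least $\pm2$ by (2.4), and the second has order at least $\mp2$. A highest vector at $p_i$ produces no pole. The simple pole produced by the lowest vector is cancelled by a zero of the second factor. The only other poles of $\Phi$ are therefore at the $y_j$.

For each $j$, change the Bethe collection by putting $(|0\rangle,-1)$ at $y_j$ and $(f_{-1}|0\rangle,1)$ at $z$. As in the unwanted terms of the algebraic Bethe Ansatz, $f(y_j)$ is replaced by $f(z)$. Denote the two factors of the new correlator by $F_j$ and $\Gamma_j$, with $y_j$ and $z$ written first in $\Gamma_j$. The charge $q$ is still $-2$ at $y_j$, and it is $0$ at $z$. Hence (4.3) holds with the same $G_\nu$:
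$$F_j\Gamma_j=\sum_\nu\eta_{j,\nu}\,G_\nu. \tag{5.5}$$

The factor $F_j$ does not depend on $y_j$. Let $a_j$ be $F_j$ with $h(y_j)$ inserted, and put $\partial_j=\partial/\partial y_j$. Then
$${\rm res}_{y_j}\Phi=a_j\Gamma_j+kF_j\,\partial_j\Gamma_j.$$
Now take (5.2) for the new collection, and compare the constant terms of its Laurent expansion at $y_j$. By (3.5), this gives
$$a_j\Gamma_j-2F_j\,\partial_j\Gamma_j=-\kappa\sum_\nu\eta_{j,\nu}\,\partial_jG_\nu.$$
Combining the last two formulas with the derivative of (5.5), we obtain
$${\rm res}_{y_j}\Phi=\kappa\sum_\nu(\partial_j\eta_{j,\nu})\,G_\nu.$$

The residues of $\Phi$ add up to zero, and the $G_\nu$ are linearly independent. Thus (5.4) becomes
$$\delta_z\Omega(s)=\Omega(\nabla s)+\beta\,\Omega(s)-d\eta,\qquad \eta=\sum_j(-1)^{j-1}\eta_j\,dy_1\cdots\widehat{dy_j}\cdots dy_M. \tag{5.6}$$
By (5.5), $\eta$ takes values in $\mathcal L$.

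It remains to remove the poles at $y_j=z$. By (3.4), the only singularity of $\eta_j$ on $U$ is a simple pole at $y_j=z$, whose residue is the coefficient of $dy_1\cdots dy_M$ in $\Omega$. Choose a smooth lift of the Schiffer variation, of type $(1,0)$ and tangent to the sections $p_i$. It differs from $\tilde\xi$ by a vertical field $v$, equal to $(w-z)^{-1}\partial_w$ plus a smooth field near $z$. Let $v$ act on all the $y_j$. The Lie derivative of $\Omega$ along the smooth lift is
$$\delta_z\Omega+d\,\iota_v\Omega=\Omega(\nabla s)+\beta\Omega+d(\iota_v\Omega-\eta).$$
The poles in $\iota_v\Omega-\eta$ cancel, so this form is smooth on $U$. Since the Lie derivative along a smooth lift represents the Gauss–Manin derivative, we have in $H^M(U,\mathcal L)$
$$\nabla^{GM}[\Omega(s)]=[\Omega(\nabla s)]+\beta\,[\Omega(s)]. \tag{5.7}$$
This holds for all Schiffer variations, hence in all directions.

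## 6 Scalar product

Define
$$(s,s')=i^{M^2}\sum_\nu\int_U\Omega_\nu(s)\wedge\overline{\Omega_\nu(s')}. \tag{6.1}$$
The sum of the integrands is single valued because $\mathcal L$ is unitary.

We first prove convergence. Let $\bar U$ be the Fulton–MacPherson compactification [FM], taken with the $p_i$ fixed. Its boundary has normal crossings. The components correspond to the loci in $C^M$ where $m\ge2$ of the $y_j$ coincide, or where $m\ge1$ of them equal one $p_i$. If $t=0$ is a local equation of a component, then $\Omega_\nu$ is $t^\alpha\,dt/t$ times a form that is regular at its generic point. It suffices to show that $\alpha>0$ for every component.

Near a given point of $C^M$, choose $(2\kappa)^g$ positions of the auxiliary points, away from the $y_j$ and $p_i$, for which the matrix of values $\theta^{2\kappa}_\nu(\zeta)$ is invertible. Solving (4.3), we write $\Omega_\nu/R$ as a combination of the corresponding correlators $F$ with holomorphic coefficients.

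Let $v$ be the vector of weight $\mu$ at the point of collision; it is the vacuum for a collision away from the $p_i$. In the expansion of $f(y_1)\cdots f(y_m)v$, the terms of degree $n-m$ in the $y_j$ have depth $n$ and weight $\mu-2m$. Let $n$ be the least depth that occurs. Adding the order $n-m$, the codimension of the locus and the degree of (4.5), we obtain three cases.

*Collision away from the $p_i$.* We can take $\alpha=n-1-m(m-1)/\kappa$. Here $n\ge m$, and $n\ge m^2/k$ by (2.1). For $m<\kappa$ the first bound gives $\alpha\ge(m-1)(1-m/\kappa)>0$. For $m\ge\kappa$ the second gives $\alpha\ge2m^2/k\kappa+m/\kappa-1>0$.

*Collision with a highest vector of weight $\lambda$.* Now $\alpha=n-m(m-\lambda-1)/\kappa$. For $m\le\lambda$ this is positive, since $n\ge0$. For $m>\lambda$ it is positive because (2.1) gives $n\ge m(m-\lambda)/k$.

*Collision with the lowest vector.* Now $\alpha=n-m(m+\lambda+1)/\kappa$. Since $f_0v=0$, we have $n\ge m$, which settles the case $m+\lambda\le k$. Otherwise (2.1) gives $n\ge m(m+\lambda)/k$, and $(m+\lambda)/k>(m+\lambda+1)/\kappa$.

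So (6.1) converges. It is positive definite by the last step of Section 4.

Next we prove invariance. Let $Y\to U$ be the finite covering defined by the monodromy group of $\mathcal L$, and let the curve vary over a small ball. The normalization of $\bar U$ in $Y$ is locally the product of the ball with a fixed singularity. Canonical resolution [BM] therefore gives a smooth proper family $\bar Y$ containing $Y$.

The $\Omega_\nu$ are single valued and square integrable on the fibres of $Y$, so they extend to holomorphic $M$-forms on the fibres of $\bar Y$. Their classes are holomorphic sections of the flat bundle $H^M(\bar Y)$. Up to the degree of the covering, (6.1) is the sum of the cup products of these classes with their conjugates. The cup product is flat.

A class in $H^M(\bar Y)$ that vanishes on $Y$ is Poincaré dual to a cycle in $\bar Y\setminus Y$. Forms of type $(0,M)$ restrict to zero on that set, so such a class has zero product with every $\overline{\Omega_\nu(s')}$. This has two consequences. First, $[\Omega(s)]=0$ in $H^M(U,\mathcal L)$ forces $(s,s)=0$, and hence $s=0$. Second, (5.7) may be used inside the cup product. For holomorphic sections $s,s'$, and any direction of type $(1,0)$, we get
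$$\partial(s,s')=(\nabla s,s')+\beta\,(s,s'). \tag{6.2}$$

Finally, we remove the dependence on the homology basis. Put
$$\rho=|P|^2\exp\Bigl(\frac\pi\kappa\,{\rm Im}\,\zeta\cdot({\rm Im}\,\tau)^{-1}{\rm Im}\,\zeta\Bigr).$$
By (A.1), $\rho$ is single valued in the auxiliary points and in the $y_j$. The $\theta_\nu^{2\kappa}$ are orthogonal and have equal norms for the Gaussian weight $|P|^2/\rho$. Hence
$$\sum_\nu|\Omega_\nu|^2={\rm const}\int_{{\rm Pic}^dC}|F\,\Gamma|^2\rho^{-1}, \tag{6.3}$$
where the integral is taken with the translation invariant measure.

The correlator $F$ does not involve the basis. The divisor of $\Gamma$ consists of diagonals and of the locus where $\sum m_aw_a$ is linearly equivalent to an effective divisor. So $\Gamma$ is independent of the basis up to a constant. For two bases, the quotient of the two densities $\rho$ is a smooth positive function on a product of copies of $C$. Its logarithm is pluriharmonic, because the form $d\zeta\cdot({\rm Im}\,\tau)^{-1}d\bar\zeta$ does not depend on the basis. The quotient is therefore constant.

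We have proved the following.

**Theorem.** *Let $g\ge1$, $k\ge1$ and $0\le\lambda_i\le k$.*

1. *The integral (6.1) converges and defines a positive definite Hermitian form on the conformal blocks. Up to a positive factor, it depends only on the pointed curve and the weights.*
2. *The map $s\mapsto[\Omega(s)]$ embeds the blocks in $H^M(U,\mathcal L)$. Its image is represented by holomorphic forms of top degree on $\bar Y$. It takes the WZW connection to the Gauss–Manin connection, up to a scalar one-form.*
3. *The WZW connection differs from the Chern connection of (6.1) by a scalar one-form. In particular, parallel transport and the action of the pure mapping class group preserve (6.1) up to a factor.*

For $N=1$ and $\lambda_1=0$, the bundle and its projective connection are pulled back from the moduli of unpointed curves. By part 3, the form is then independent of $p_1$ up to a factor. For $g\ge3$, Laszlo's identification [La] makes (6.1) an invariant scalar product for Hitchin's connection on the rank two theta functions of level $k$.

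## 7 Comments

For $g=1$ the number $M$ is the total spin $\frac12\sum\lambda_i$, and $u$ plays the role of the gauge parameter of [ST]. The factors of (4.4) that carry the exponent $1/\kappa$ are stationary in the $y_j$ when, after an integer shift of $\nu$,
$$\sum_i\frac{\lambda_i}2\,\frac{\theta_{11}'}{\theta_{11}}(y_j-p_i)=-\pi i\nu+\sum_{l\ne j}\frac{\theta_{11}'}{\theta_{11}}(y_j-y_l).$$
Here $\theta_{11}$ is the odd Jacobi function. These are the Bethe equations of the XYZ Gaudin model. In [ST] they make the unwanted terms vanish, while in (5.6) the unwanted terms are exact for all $y_j$.

Several questions are left open. First, the integral proposed in [Ga] for $g\ge2$ uses a different family of bundles. We have not shown that it converges or that it equals (6.1).

Second, the scalar product is determined here only up to a factor. To fix this factor compatibly with the sewing of curves, one would have to follow (6.1) to the boundary of the moduli space. We also do not characterize the image of $\Omega$ among all square integrable forms.

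Third, the argument is limited to SU(2). It uses a line bundle of degree $g-1$ for the single positive root. In higher rank and for $g\ge2$, the bundles attached to the positive roots cannot all have this degree.

## A Review of the prime form

We recall the standard facts from [Fa] and [VV]. Let $\mathcal A_c,\mathcal B_c$ be the canonical cycles. The holomorphic differentials $\omega=(\omega_1,\dots,\omega_g)$ are normalized on the $\mathcal A_c$, their $\mathcal B$-periods form $\tau$, and $A=\int\omega$.

The prime form $E(w,w')$ is antisymmetric and has weight $-\frac12$ in each variable. It vanishes only when $w=w'$ on $C$, and $E(w+t,w)=t+O(t^3)$. The differential $\sigma$ has weight $g/2$ and is holomorphic without zeros on $\tilde C$. The vector $\Delta$ is such that $\theta(\sum m_aA(w_a)-\Delta)$, with $\sum m_a=g-1$, vanishes exactly on the effective classes.

Put $K(w)=(g-1)A(w)-\Delta$. Up to signs, $E$ and $\sigma$ are invariant under $\mathcal A_c$, and
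$$\frac{E(w+\mathcal B_c,w')}{E(w,w')}=e^{-\pi i\tau_{cc}-2\pi i(A_c(w)-A_c(w'))},\qquad \frac{\sigma(w+\mathcal B_c)}{\sigma(w)}=e^{\pi i(g-1)\tau_{cc}+2\pi iK_c(w)}. \tag{A.1}$$

We now prove (3.6). For a holomorphic family of differentials $\varphi$ of weight $\gamma$, the variation $\delta_z\varphi$ has the polar part of $\varphi'(w)/(z-w)+\gamma\varphi(w)/(z-w)^2$. Write $\ell(w)=\ell(z,w)$. Comparing poles and periods gives Rauch's formulas
$$\delta_z\tau_{cc'}=2\pi i\,\omega_c(z)\omega_{c'}(z),\qquad \delta_z\bigl(A(w)-A(w')\bigr)=\omega(z)\bigl(\ell(w)-\ell(w')\bigr),$$
$$\delta_z\log E(w,w')=-\tfrac12\bigl(\ell(w)-\ell(w')\bigr)^2. \tag{A.2}$$

With $S=\sigma'(z)/\sigma(z)$, we also have
$$\delta_z\log\sigma(w)=\tfrac{g-1}2\,\ell(w)^2+S\,\ell(w)-\tfrac12\,\partial_z\ell(w)+\beta, \tag{A.3}$$
$$\delta_zK(w)=\bigl((g-1)\ell(w)+S\bigr)\omega(z)-\tfrac12\,\omega'(z). \tag{A.4}$$
To see this, consider the difference of the two sides of (A.3) as a function of $w$, omitting $\beta$. It is regular at $w=z$, because $\ell(w)=(z-w)^{-1}+O(z-w)$, and it is invariant under $\mathcal A_c$. Under $\mathcal B_c$ we have $\ell\to\ell+2\pi i\omega_c(z)$. By (A.1), the difference then changes by $2\pi i$ times the $c$-th component of the difference of the two sides of (A.4). By (A.2), this increment does not depend on $w$.

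The differential of our function is thus a holomorphic one-form on $C$ with zero $\mathcal A$-periods, so it vanishes. This proves both (A.3) and (A.4).

Return to (3.2) with general $(L,Q)$, and put $j=\sum q_a\ell(w_a)+QS$, so that $J=j+L\omega\cdot\partial_\zeta$. Using $\sum q_a=Q(g-1)$, we obtain from (A.2)–(A.4)
$$\delta_z\log P=\frac{j^2-Qj'}{2L}+\beta,\qquad \delta_z\zeta=j\,\omega-\frac Q2\,\omega'.$$
Termwise differentiation shows that the variation of $\tau$ acts on $\theta_\nu^L$ as $\frac L2(\omega\cdot\partial_\zeta)^2$. The sum of these three contributions is (3.6).

## References

[AU] J. E. Andersen, K. Ueno, Invent. Math. 201 (2015) 519.

[Be] P. Belkale, J. Math. Pures Appl. 98 (2012) 367.

[BM] E. Bierstone, P. Milman, Invent. Math. 128 (1997) 207.

[DM] M. De Renzi, J. Martel, *Homological model for quantum representations of mapping class groups*, preprint (2022).

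[EY] T. Eguchi, S.-K. Yang, Mod. Phys. Lett. A5 (1990) 1693.

[Fa] J. Fay, *Theta Functions on Riemann Surfaces*, Lecture Notes in Math. 352, Springer (1973).

[FB] E. Frenkel, D. Ben-Zvi, *Vertex Algebras and Algebraic Curves*, 2nd ed., AMS (2004).

[FG] F. Falceto, K. Gawędzki, Commun. Math. Phys. 183 (1997) 267.

[FGK] F. Falceto, K. Gawędzki, A. Kupiainen, Phys. Lett. B260 (1991) 101.

[FM] W. Fulton, R. MacPherson, Ann. of Math. 139 (1994) 183.

[FV] G. Felder, A. Varchenko, Int. Math. Res. Notices (1995) 221.

[Ga] K. Gawędzki, Commun. Math. Phys. 169 (1995) 329.

[Go] P. Godfard, *Hodge structures on conformal blocks*, preprint (2024).

[Hi] N. Hitchin, Commun. Math. Phys. 131 (1990) 347.

[Ka] V. Kac, *Infinite Dimensional Lie Algebras*, 3rd ed., Cambridge (1990).

[KS] Y. Kazama, H. Suzuki, Nucl. Phys. B321 (1989) 232.

[La] Y. Laszlo, J. Differential Geom. 49 (1998) 547.

[Lo1] E. Looijenga, J. Geom. Phys. 59 (2009) 654.

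[Lo2] E. Looijenga, *Conformal blocks and the cohomology of configuration spaces of curves*, preprint (2021).

[Ra] T. R. Ramadas, Ann. of Math. 169 (2009) 1.

[ST] E. K. Sklyanin, T. Takebe, *Algebraic Bethe Ansatz for XYZ Gaudin model*, Phys. Lett. A219 (1996) 217.

[TUY] A. Tsuchiya, K. Ueno, Y. Yamada, Adv. Stud. Pure Math. 19 (1989) 459.

[VV] E. Verlinde, H. Verlinde, Nucl. Phys. B288 (1987) 357.
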